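\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rot}{\intercal}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\mathbb{E}}

\title{\bf Constructing Optimal Ultrasparsifiers\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every weighted graph on $n$ vertices has a reweighted subgraph with at most $n-1+n/k$ edges and relative condition number $O(k\log k)$, and we find one in almost-linear time. We also show that $\Omega(k\log k)$ is necessary whenever $2\le k\le n/\log n$. In this range, this settles the ultrasparsifier problem of Spielman and Teng up to a constant factor. Earlier upper bounds were $O(k^2)$, $O(k\log n\log\log n)$ and, for $k\ge\log^{\Omega(1)}n$, $k^{1+o(1)}$. The earlier lower bound was $\Omega(k)$.

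The algorithm joins two ingredients: Lee and Sun's sampling by relative effective resistance, run between barriers that move in few effective dimensions, and a spanning forest whose small scales are controlled in operator norm instead of by stretch.

\medskip\noindent\textbf{keywords:} spectral sparsification, ultrasparsifiers, preconditioning
\end{abstract}

\section{Introduction}

A sparsifier is a graph with few edges that can replace a given graph in a computation. The extreme case is an \emph{ultrasparsifier}, a spanning tree with a small number $h$ of additional edges. Eliminating vertices of degree one and two reduces a Laplacian system on such a graph to a system with $O(h)$ unknowns. This reduction drives the nearly-linear time solver of Spielman and Teng~\cite{ST} and many of its successors~\cite{KMP,JS}. Its efficiency depends on how well $n-1+h$ edges can approximate the input.

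Formally, let $G$ be a connected weighted graph on $n$ vertices, and let $H$ be a subgraph of $G$ with new positive weights. The \emph{relative condition number} $\kappa(G,H)$ is the least $\kappa$ for which some rescaling of $H$ satisfies
\[
L_H\preceq L_G\preceq \kappa\cdot L_H .
\]
We ask for the best $\kappa$ that can be guaranteed with $n-1+h$ edges. Throughout, $k\triangleq n/\max\{h,1\}$.

Ultrasparsifiers were introduced in~\cite{ST}, with a loss polylogarithmic in $n$. Koutis, Miller and Peng~\cite{KMP} obtained $k\log^2n\,(\log\log n)^{O(1)}$ in nearly-linear time. Kolla, Makarychev, Saberi and Teng~\cite{KMST} took up the question of the best trade-off. With the spanning trees of Abraham and Neiman~\cite{AN}, their polynomial-time method gives $O(k\log n\log\log n)$, against a lower bound of $\Omega(k)$. Jambulapati and Sidford~\cite{JS} proved $O(k^2)$ for all $k$, and $k^{1+o(1)}$ when $k=\omega(\log^{\delta}n)$ for a fixed $\delta>0$. These are the best bounds known to us. Sparsifiers of optimal order have recently been found for $\ell_1$ norms~\cite{RR}, abelian Cayley graphs~\cite{BKMT} and Eulerian graphs~\cite{PSZZ}, but those results concern the regime of small error and many edges.

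We show that the answer is $k\log k$. The upper bound is as follows.

\begin{thm}\label{thm:upper}
Fix an integer $q\ge10$. Let $G$ be a connected weighted graph with $n$ vertices and $m$ edges, and let $0\le h\le n$. Then $G$ has a reweighted subgraph $H$ with at most $n-1+h$ edges and
\[
\kappa(G,H)=O\bigl(q^2k\log(qk)\bigr).
\]
If the ratio between any two weights is $n^{O(1)}$, then a randomized algorithm finds such an $H$ with probability at least $3/4$ in $\widetilde O(m\cdot n^{3/q})$ time.
\end{thm}

The logarithm cannot be removed, even for unweighted graphs of bounded degree.

\begin{thm}\label{thm:lower}
There is a constant $c>0$ such that a uniformly random $4$-regular graph $G$ on $n$ vertices has the following property with probability $1-o(1)$. For all $0\le h\le n/2$, every reweighted subgraph $H$ with at most $n-1+h$ edges satisfies
\[
\kappa(G,H)\ge c\cdot\min\{n,\;k\log k\}.
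\]
\end{thm}

With $q=10$, the two theorems match for all $\log n\le h\le n/2$. They do not match for $h=o(\log n)$. In particular, for spanning trees we improve the upper bound from $O(n\log n\log\log n)$ to $O(n\log n)$, but we leave open whether $O(n)$ holds.

The extra edges are chosen by a procedure that applies to arbitrary vectors.

\begin{thm}\label{thm:general}
Let $q\ge10$ and $1\le\tau\le n$ be integers. Let $v_1,\dots,v_m$ be vectors in a space of dimension at most $n$ such that $M=\sum_i v_iv_i^{\rot}$ satisfies $M\preceq I$ and $\tr M\le\tau$. With probability at least $9/10$, Algorithm~\ref{alg:sample} returns scalars $c_i\ge0$, at most $4800q\tau$ of them nonzero, with
\[
\Bigl\|\sum_i c_iv_iv_i^{\rot}-M\Bigr\|\le \frac15 .
\]
It computes its sampling probabilities $O(n^{2/q})$ times.
\end{thm}

The existence of $O(\tau)$ such vectors is known~\cite{KMST,CNW}. What Theorem~\ref{thm:general} adds is the small number of rounds, on which our running time rests. We obtain it from the central idea of Lee and Sun~\cite{LS}: sample by effective resistance relative to two barriers, and keep the spectrum far enough from the barriers that the same probabilities serve for many samples. Section~\ref{sec:algo} explains how this fits with the forest.

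\paragraph{Preliminaries}
We write $\log$ for $\log_2$, and $\widetilde O$ hides factors polylogarithmic in $n$. For an edge $e=uv$ let $b_e=\mathbf 1_u-\mathbf 1_v$, so that $L_G=\sum_e w_eb_eb_e^{\rot}$. We abbreviate $f^{\rot}Lf$ to $L(f)$, and $L^{+}$ is the pseudoinverse. Edge $e$ has length $\ell_e=1/w_e$, and distances refer to these lengths. By Cauchy--Schwarz, if $u$ and $v$ are joined in a graph $T$ by a path of length $\lambda$, then
\begin{equation}\label{eq:path}
(f(u)-f(v))^2\le\lambda\cdot L_T(f).
\end{equation}
For a loopless multigraph $\Gamma$ with $m_\Gamma$ edges and a vertex set $C$, let $\bar C$ be the complement and $w(\partial C)$ the total weight of the edges between $C$ and $\bar C$. The volume $\vol_\Gamma(C)$ is the sum of the \emph{unweighted} degrees in $C$.

\section{Algorithm}\label{sec:algo}

\subsection{Overview of Our Approach}

We may first reduce to $m=O(n)$. Following~\cite{KMP,KMST}, we then scale up a forest $F$ by a factor $K$, keep all of it, and sparsify the other edges relative to it. If those edges have Laplacian $L_2$, the number we must keep is of order
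\[
\tr\bigl((KL_F+L_2)^{+}L_2\bigr).
\]
This trace is usually bounded through the total stretch. Taking $K=O(k\log k)$ in that argument would call for average stretch $O(\log k)$. On a graph made of pieces of size $k/10$, this amounts to asking for spanning trees of optimal stretch.

We avoid that requirement by treating two kinds of edges differently. The graph is cut into clusters with $O(k)$ edges each, which hang from $O(n/k)$ roots. Only the edges between clusters enter the trace, and on average they are within stretch $O(\log k)$ of the roots. The edges inside clusters are never sampled. For them it suffices that their Laplacian is at most $KL_F$. This is a weaker demand than low stretch, because disjoint subproblems contribute their maximum instead of their sum. A subproblem that is $2^j$ times smaller can therefore afford cuts that are $2^{j/2}$ times more expensive. We spend this slack on keeping distances to the roots almost intact.

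It remains to sample a number of edges proportional to the trace. The algorithm of~\cite{LS}, which builds on~\cite{BSS,AZLO,SS}, keeps a sum $A$ of sampled matrices between barriers $\ell I$ and $uI$, using the potential $\tr(uI-A)^{-q}+\tr(A-\ell I)^{-q}$. It takes a number of samples proportional to the dimension, which is too many here. We move the barriers along $M$ instead of $I$. At time $t$ the two gaps are
\begin{equation}\label{eq:gaps}
X=I+1.1\,tM-A,\qquad Y=I+A-0.9\,tM .
\end{equation}
We also subtract from $x^{-q}$ its tangent at $1$, so that eigenvalues near $1$ cost almost nothing:
\begin{equation}\label{eq:pot}
\Phi\triangleq\tr\varphi(X)+\tr\varphi(Y),\qquad \varphi(x)\triangleq x^{-q}-1+q(x-1)\ge0 .
\end{equation}
The subtracted terms are deterministic, since $X+Y$ does not depend on $A$. As a result $\Phi$ stays of order $q\tau$, whatever the dimension.

The lower bound has a different source. In a random regular graph, a subgraph with few independent cycles must contain paths of length $\Omega(\log k)$ without branching. Each extra edge thus adds conductance only $O(1/\log k)$.

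\subsection{Algorithm Description}

\paragraph{Splits.}
Let $\Gamma$ be connected with at least two vertices and a root $r$. Write $d(v)=\dist_\Gamma(r,v)$ and $\Delta=\max_v d(v)$. Fix a shortest path $P$ from $r$ to a vertex at distance $\Delta$. For $0<\eps\le1/2$ define
\[
s(v)\triangleq\max_{p\in P}\bigl\{d(v)-\dist_\Gamma(p,v)-(1-\eps)d(p)\bigr\}.
\]
This is the distance that $v$ saves when travel along $P$ is discounted by the factor $1-\eps$. For a threshold $a$ in the window $\mathcal I\triangleq[\frac78\eps\Delta,\frac{15}{16}\eps\Delta]$, the \emph{cone} is
\[
C_a\triangleq\{v:s(v)>a\}.
\]
Its \emph{center} $x$ is the first vertex of $P$ with $\eps d(x)>a$, and $y$ denotes the vertex before $x$ on $P$. These sets are the petals of~\cite{AN} with an adjustable discount. Petals in turn descend from the cones of~\cite{EEST}.

\paragraph{Trees.}
The procedure $\textsc{Tree}(\Gamma_0,r_0)$ is recursive. Let $m_0=m_{\Gamma_0}$. A subproblem $(\Gamma,r)$ has \emph{class} $j$ if $2^{-j-1}m_0<m_\Gamma\le2^{-j}m_0$. A single vertex has class $\infty$ and is returned as it is. In class $j<\infty$ we take $\eps=\eps_j\triangleq2^{-1-j/2}$ and choose a cone $C$ with
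\begin{equation}\label{eq:cheap}
\Delta\cdot w(\partial C)\le128\,\eps^{-1}\log(2m_\Gamma)\cdot\min\{\vol_\Gamma(C),\vol_\Gamma(\bar C)\}.
\end{equation}
We recurse on $(\Gamma[C],x)$ and $(\Gamma[\bar C],r)$, and join the two trees by the edge $yx$ of $P$.

\paragraph{Forests and sampling.}
Algorithm~\ref{alg:forest} builds the forest. Algorithm~\ref{alg:sample} does the sampling, with parameters
\[
\theta=\frac1{20q},\quad \delta=\frac{\theta}{24\tau},\quad \mu=\frac12(80q\tau)^{-1/q},\quad \eta=\frac{\mu\, n^{-1/q}}{20},\quad N=\max\{1,\lfloor\eta/\delta\rfloor\}.
\]
As in~\cite{LS}, the \emph{relative effective resistance} of $v_i$ is $R_i\triangleq v_i^{\rot}(X^{-1}+Y^{-1})v_i$. We allow a total probability of $1/100$ that some estimate of these numbers is wrong.

\begin{algorithm}[ht]
\caption{$\textsc{Forest}(G,z)$, for an integer $1\le z\le m$}\label{alg:forest}
\begin{algorithmic}[1]
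\State Choose a set $S$ of roots by Lemma~\ref{lem:roots}, and set $F=\emptyset$.
\State Let $\Gamma$ be $G$ with $S$ merged into one root $r$ and with loops deleted.
\While{$\Gamma$ has a vertex other than $r$}
\State With $\eps=1/2$, choose a cone $C$ such that $\Delta\cdot w(\partial C)\le256\log(4z)\vol_\Gamma(C)$.
\State Add the edge $yx$ and $\textsc{Tree}(\Gamma[C],x)$ to $F$, and delete $C$ from $\Gamma$.
\EndWhile
\State \Return $F$, the set $E_1$ of edges inside the deleted cones, and the set $E_2$ of all other edges.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Sampling between the barriers \eqref{eq:gaps}}\label{alg:sample}
\begin{algorithmic}[1]
\State $A=0$ and $t=0$.
\For{$10/\delta=4800q\tau$ steps, divided into batches of $N$ steps (the last may be shorter)}
\If{this step starts a batch}
\State Compute estimates with $R_i\le\widetilde R_i\le4R_i$. Abort if $\sum_i\widetilde R_i>24\tau$.
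\EndIf
\State Pick index $i$ with probability $\widetilde R_i/(24\tau)$, and no index with the remaining probability.
\State If $i$ was picked, add $(\theta/\widetilde R_i)\,v_iv_i^{\rot}$ to $A$. In either case increase $t$ by $\delta$.
\EndFor
\State \Return the coefficients of $A/10$.
\end{algorithmic}
\end{algorithm}

\section{Analysis}

Sections~\ref{sec:split} and~\ref{sec:forest} treat the forest, Section~\ref{sec:sample} the sampling, and Section~\ref{sec:lb} the lower bound. The theorems are proved in Section~\ref{sec:main}.

\subsection{Analysis of a Single Split}\label{sec:split}

\begin{lem}\label{lem:cone}
Let $a\in\mathcal I$, $C=C_a$ and $\beta=1/(1-\eps)$. Then $r,y\in\bar C$ and $x\in C$. Both $\Gamma[C]$ and $\Gamma[\bar C]$ are connected, and distances from $r$ in $\Gamma[\bar C]$ equal those in $\Gamma$. Moreover $d(x)>7\Delta/8$, and for $v\in C$ the distance $d_C(v)$ from $x$ to $v$ in $\Gamma[C]$ satisfies
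\begin{align}
\ell_{yx}+d_C(v)&\le\beta\,(d(v)-d(y)),\label{eq:c1}\\
d(x)+\beta\, d_C(v)&\le\beta\, d(v),\label{eq:c2}\\
d_C(v)&\le3\Delta/16.\label{eq:c3}
\end{align}
\end{lem}

\begin{proof}
By the triangle inequality, the term of $p$ in the definition of $s(v)$ is at most $\eps d(p)$. Since $P$ is a shortest path, $s(p)=\eps d(p)$ for $p\in P$. So $C\cap P$ is the part of $P$ from $x$ on, and $d(x)>a/\eps\ge7\Delta/8$.

If $u$ lies on a shortest path from $r$ to $v$, then $d(v)-\dist(p,v)\ge d(u)-\dist(p,u)$ for all $p$, and so $s(v)\ge s(u)$. Hence shortest paths from $r$ to vertices of $\bar C$ stay in $\bar C$.

Now let $v\in C$, and let $p$ attain the maximum in $s(v)$. Then $\eps d(p)\ge s(v)>a$, so $p\in C$. If $u$ lies on a shortest path from $p$ to $v$, then $d(u)-\dist(p,u)\ge d(v)-\dist(p,v)$, so $s(u)\ge s(v)$ and $u\in C$. Therefore
\begin{equation}\label{eq:via}
d_C(v)\le d(p)-d(x)+\dist(p,v)=d(v)-d(x)+\eps d(p)-s(v).
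\end{equation}
The first bound in \eqref{eq:via}, together with $s(v)>a\ge\eps d(y)$, gives
\[
(1-\eps)\bigl(\ell_{yx}+d_C(v)\bigr)\le(1-\eps)(d(p)-d(y))+\dist(p,v)=d(v)-s(v)-(1-\eps)d(y)\le d(v)-d(y),
\]
which is \eqref{eq:c1}. Since $\eps d(p)-s(v)\le\eps\Delta-a\le\eps\Delta/8$, we also have
\[
d_C(v)\le d(v)-d(x)+\eps\Delta/8 .
\]
This implies \eqref{eq:c3}. It also implies \eqref{eq:c2}, because $\beta\eps=\beta-1$ and $d(x)\ge\Delta/8$.
\end{proof}

The thresholds are found by region growing~\cite{Awe}.

\begin{lem}\label{lem:grow}
Let $\mathcal I'$ be the upper or the lower closed half of $\mathcal I$. Let $D_a=C_a$ for all $a$, or let $D_a=\bar C_a$ for all $a$. If $\vol_\Gamma(D_a)\le\nu$ for all $a\in\mathcal I'$, then some $a\in\mathcal I'$ satisfies
\[
\Delta\cdot w(\partial C_a)\le128\,\eps^{-1}\log(2\nu)\vol_\Gamma(D_a).
\]
Consequently, a cone satisfying \eqref{eq:cheap} exists.
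\end{lem}

\begin{proof}
Divide $\mathcal I'$, which has length $\eps\Delta/32$, into $\Lambda=\lfloor\log\nu\rfloor+1$ equal closed intervals. The function $\vol_\Gamma(D_a)$ is monotone with values in $[1,\nu]$. So on one of the intervals it stays between its minimum $\nu_0$ there and $2\nu_0$. At most $2\nu_0$ edges are cut by some threshold in this interval. The values of $s$ at the ends of an edge $e$ differ by at most $2\ell_e$, so $e$ contributes at most $2\ell_ew_e=2$ to the integral of $w(\partial C_a)$. The average of $w(\partial C_a)$ over the interval is therefore at most $4\nu_0\cdot32\Lambda/(\eps\Delta)$.

For \eqref{eq:cheap}, take $\nu=m_\Gamma$, which is half of the total volume. If the cone at the midpoint of $\mathcal I$ has volume at most $\nu$, use the upper half with $D_a=C_a$. Otherwise use the lower half with $D_a=\bar C_a$.
\end{proof}

\subsection{Analysis of the Forest}\label{sec:forest}

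Let $\alpha_j\triangleq\prod_{i\ge j}(1-\eps_i)^{-1}$ and $\alpha_\infty\triangleq1$. Then $\alpha\triangleq\alpha_0$ is a finite absolute constant.

\begin{lem}\label{lem:tree}
The spanning tree $T=\textsc{Tree}(\Gamma_0,r_0)$ satisfies $\dist_T(r_0,v)\le\alpha\dist_{\Gamma_0}(r_0,v)$ for all $v$, and
\[
L_{\Gamma_0}\preceq c_0\,m_0\log(2m_0)\cdot L_T
\]
for an absolute constant $c_0\ge1$.
\end{lem}

\begin{proof}
When a subproblem of class $j$ is split, at most one of the two parts has class $j$, and any other part has a larger class.

We prove by induction that the tree of a class-$j$ subproblem $(\Gamma,r)$ satisfies $\dist_T(r,v)\le\alpha_jd(v)$. For $v\in\bar C$ this is the induction hypothesis. Let $v\in C$, and note that $\alpha_j=\beta\alpha_{j+1}$. If $\Gamma[C]$ has class larger than $j$, then \eqref{eq:c1} gives
\[
\dist_T(r,v)\le\alpha_jd(y)+\alpha_{j+1}\bigl(\ell_{yx}+d_C(v)\bigr)\le\alpha_jd(v).
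\]
Otherwise $\Gamma[\bar C]$ has class larger than $j$, and \eqref{eq:c2} gives
\[
\dist_T(r,v)\le\alpha_{j+1}d(x)+\alpha_jd_C(v)\le\alpha_jd(v).
\]

Every edge of $\Gamma_0$ is cut in exactly one split. If it is cut when $\Gamma$ is split, then its ends are within distance $2\alpha\Delta$ in the subtree $T[\Gamma]$. By \eqref{eq:path}, the edges cut in this split have Laplacian at most $2\alpha\Delta\,w(\partial C)\cdot L_{T[\Gamma]}$.

The subproblems of class $j$ form maximal chains $\Gamma_1\supset\Gamma_2\supset\cdots$, in which each member is a part of the previous one. Distinct chains are vertex-disjoint. In each split of a chain, choose a part that is not the next member. The chosen parts are disjoint, so the minima in \eqref{eq:cheap} add up along the chain to at most $2m_{\Gamma_1}\le2^{1-j}m_0$. The edges cut along the chain thus have Laplacian at most
\[
2\alpha\cdot128\,\eps_j^{-1}\log(2m_0)\cdot2^{1-j}m_0\cdot L_{T[\Gamma_1]}=1024\,\alpha\,2^{-j/2}m_0\log(2m_0)\cdot L_{T[\Gamma_1]} .
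\]
Because the chains are disjoint, the same bound with $L_T$ in place of $L_{T[\Gamma_1]}$ holds for all edges cut in class $j$. Summing over $j$ finishes the proof.
\end{proof}

The roots form a density net in the sense of~\cite{CDG}. We compute it by sampling, in the manner of~\cite{Coh}.

\begin{lem}\label{lem:roots}
Let $1\le z\le m$. In $\widetilde O(m)$ time one can find a nonempty set $S$ with $|S|\le3m/z$ such that, with probability at least $1-n^{-8}$, for every vertex $v$, every ball around $v$ of radius less than $\dist(v,S)/2$ has volume less than $2z$.
\end{lem}

\begin{proof}
Let $b=\lceil40\ln n\rceil$. Place $\lceil2mb/z\rceil$ tokens independently at vertices chosen in proportion to their unweighted degrees. For each $v$ list the $b$ nearest tokens, and let $\sigma(v)$ be the distance to the last of them. Dijkstra's algorithm with $b$ labels per vertex does this in $\widetilde O(m)$ time.

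Scan the vertices by increasing $\sigma$. Add $v$ to $S$ if its list is disjoint from the lists of the vertices already added. Then $|S|\le2m/z+1\le3m/z$. Every $v$ shares a token with some $u\in S$ that has $\sigma(u)\le\sigma(v)$, so $\dist(v,S)\le2\sigma(v)$.

A ball of volume at least $2z$ holds at least $2b$ tokens in expectation. It holds fewer than $b$ with probability at most $e^{-b/4}\le n^{-10}$. There are at most $n^2$ balls. So with probability at least $1-n^{-8}$, every such ball has radius at least $\sigma$ of its center.
\end{proof}

\begin{lem}\label{lem:forest}
Assume that $S$ satisfies the conclusion of Lemma~\ref{lem:roots}. Let $F,E_1,E_2$ be the output of Algorithm~\ref{alg:forest}, let $L_1,L_2$ be the Laplacians of $E_1,E_2$, and put $K=c_0z\log(2z)$ and $B=KL_F+L_2$. Then
\[
L_G\preceq B\preceq(K+1)L_G\qquad\text{and}\qquad\tr(B^{+}L_2)\le c_1m/z
\]
for an absolute constant $c_1\ge1$.
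\end{lem}

\begin{proof}
By Lemma~\ref{lem:cone}, $d(v)=\dist_G(v,S)$ holds throughout the loop. By \eqref{eq:c3}, every cone $C_a$ lies in a ball of $G$ around its center $x$ of radius $3\Delta/16<d(x)/2$. Its volume is therefore less than $2z$, and Lemma~\ref{lem:grow} supplies the cone that the algorithm asks for.

The deleted cones are disjoint and have fewer than $z$ edges each, so Lemma~\ref{lem:tree} gives $L_1\preceq KL_F$. Since $L_G=L_1+L_2$ and $F\subseteq G$, the first claim follows.

Each component of $F$ contains exactly one root. Let $d_F(v)$ be the distance in $F$ from $v$ to its root. We show $d_F(v)\le2\alpha d(v)$ by induction over the cones in reverse order of deletion. For $v$ in a cone $C$, Lemma~\ref{lem:tree} and \eqref{eq:c1} with $\beta=2$ give
\[
d_F(v)\le2\alpha d(y)+\alpha\bigl(\ell_{yx}+d_C(v)\bigr)\le2\alpha d(v).
\]
An edge of $E_2$ either joins two roots or is cut in exactly one iteration. In that iteration both of its ends have $d\le\Delta$. The volumes of the cones add up to at most $2m$, so
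\begin{equation}\label{eq:rooted}
\sum_{uv\in E_2}w_{uv}\bigl(d_F(u)+d_F(v)\bigr)\le4\alpha\cdot256\log(4z)\cdot2m .
\end{equation}

The form $B$ is an inner product on functions modulo constants, and $\tr(B^+L_2)=\sum_iL_2(f_i)$ for any orthonormal basis $\{f_i\}$. Choose the basis so that $f_1,\dots,f_{n-|S|}$ span the space $U$ of functions vanishing on $S$. Each of the other $|S|-1$ basis vectors contributes at most $1$. Applying \eqref{eq:path} to $F$ with its roots merged gives
\[
\sum_{i\le n-|S|}\bigl(f_i(u)-f_i(v)\bigr)^2=\max_{0\ne f\in U}\frac{(f(u)-f(v))^2}{B(f)}\le\frac{d_F(u)+d_F(v)}{K}.
\]
With \eqref{eq:rooted}, the trace is at most $3m/z+O(m\log(2z))/K=O(m/z)$.
\end{proof}

\subsection{Analysis of the Sampling}\label{sec:sample}

We quote two results. The first is the matrix Chernoff bound.

\begin{lem}[\cite{Tropp}]\label{lem:chernoff}
Let $Z_1,\dots,Z_N$ be independent random matrices of dimension at most $n$, with $0\preceq Z_j\preceq\theta I$ and $\sum_j\E Z_j\preceq\rho I$. Then for $\lambda\ge\rho$,
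\[
\mathbb P\Bigl[\bigl\|\textstyle\sum_jZ_j\bigr\|\ge\lambda\Bigr]\le n\,(e\rho/\lambda)^{\lambda/\theta}.
\]
\end{lem}

\begin{lem}[\cite{AZLO}; see {\cite[Lemma 3.4]{LS}}]\label{lem:update}
Let $q\ge10$ be an integer, let $Z\succ0$, and suppose $w^{\rot}Z^{-1}w\le1/(10q)$. Then
\begin{align*}
\tr(Z-ww^{\rot})^{-q}&\le\tr Z^{-q}+1.1\,q\,w^{\rot}Z^{-q-1}w,\\
\tr(Z+ww^{\rot})^{-q}&\le\tr Z^{-q}-0.9\,q\,w^{\rot}Z^{-q-1}w .
\end{align*}
\end{lem}

A bounded potential gives both a margin from the barriers and a bound on the total resistance.

\begin{lem}\label{lem:margin}
If $X,Y\succ0$ and $\Phi\le40q\tau$, then $X,Y\succeq\mu I$ and $\sum_iR_i\le6\tau$.
\end{lem}

\begin{proof}
For $0<x\le1/2$ we have $\varphi(x)\ge x^{-q}-1-q\ge x^{-q}/2$. Let $\sum'$ run over the eigenvalues $x\le1/2$ of $X$ and of $Y$. Then $\sum'x^{-q}\le80q\tau$, which gives the first claim. It also gives $\sum'x^{-1}\le2^{1-q}\cdot80q\tau\le2\tau$. Since $M\preceq I$,
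\[
\sum_iR_i=\tr\bigl(M(X^{-1}+Y^{-1})\bigr)\le4\tr M+{\sum}'x^{-1}\le6\tau.\qedhere
\]
\end{proof}

Consider one step. Let $X^\circ,Y^\circ$ be the gaps at the start of its batch, and let $W$ be the sum of the matrices added earlier in that batch. Call the step \emph{safe} if all earlier steps were safe, $\Phi\le40q\tau$ held at the start of the batch, the estimates of the batch are correct, and $W\preceq X^\circ/2$. Safety is determined before the step draws its sample. By Lemma~\ref{lem:margin}, a safe step does not abort.

\begin{lem}\label{lem:step}
A safe step keeps $X$ and $Y$ positive definite and does not increase $\tr X^{-q}+\tr Y^{-q}$ in conditional expectation.
\end{lem}

\begin{proof}
Move the barriers first, and write $X'=X+1.1\,\delta M$ and $Y'=Y-0.9\,\delta M$. Then $X'\succeq X^\circ-W\succeq X^\circ/2$ and $Y'\succeq Y^\circ-N\delta M$. If $N>1$, then $N\delta M\preceq\eta I\preceq Y^\circ/20$. If $N=1$, then
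\[
\delta M\preceq\delta\tr\bigl(M(Y^\circ)^{-1}\bigr)\,Y^\circ\preceq6\tau\delta\,Y^\circ\preceq Y^\circ/2 .
\]
In both cases $Y'\succeq Y^\circ/2$.

Let $ww^{\rot}$ be the matrix added in this step, possibly zero. Both $w^{\rot}X'^{-1}w$ and $w^{\rot}Y'^{-1}w$ are at most $2\theta=1/(10q)$, so the new gaps are positive definite. Since $\E[ww^{\rot}]=\delta M$, Lemma~\ref{lem:update} gives
\begin{align*}
\E\tr(X'-ww^{\rot})^{-q}&\le\tr X'^{-q}+1.1\,q\delta\tr(X'^{-q-1}M)\le\tr X^{-q},\\
\E\tr(Y'+ww^{\rot})^{-q}&\le\tr Y'^{-q}-0.9\,q\delta\tr(Y'^{-q-1}M)\le\tr Y^{-q}.
\end{align*}
In each line the second inequality is the tangent inequality for the convex function $Z\mapsto\tr Z^{-q}$, taken at $X'$ and at $Y'$ respectively.
\end{proof}

\subsection{Analysis of the Lower Bound}\label{sec:lb}

The next lemma collects standard facts about random regular graphs. It is proved in Section~\ref{sec:random}.

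\begin{lem}\label{lem:random}
With probability $1-o(1)$, a uniformly random $4$-regular graph $G$ on $n$ vertices has the following two properties.
\begin{enumerate}
\item[(a)] The second smallest eigenvalue of $L_G$ is at least $1/2$.
\item[(b)] Every subgraph with $1\le s\le e^{-10}n$ vertices has fewer than $s+10s/\ln(n/s)$ edges.
\end{enumerate}
\end{lem}

Property (b) lets us take sparse subgraphs apart along long paths, a device used in~\cite{ABLT,CMM} for other purposes. A \emph{pseudoforest} is a graph with at most one cycle in each component.

\begin{lem}\label{lem:chi}
Let $G$ satisfy (b), and suppose $g\triangleq\lfloor(\ln k)/120\rfloor\ge1$. Let $H_0$ be an unweighted connected spanning subgraph of $G$ with at most $n-1+h$ edges. Then there is a function $\chi:V\to[0,1]$ with $L_{H_0}(\chi)\le3h/g$ such that each of the sets $\{\chi>0\}$ and $\{\chi<1\}$ induces a pseudoforest in $H_0$.
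\end{lem}

\begin{proof}
The \emph{excess} of a connected graph is its number of edges minus its number of vertices. Let $\ex(\Gamma)$ be the sum of the positive excesses of the components of $\Gamma$. It is at most the dimension of the cycle space, so $\ex(\Gamma)\le h$ for all $\Gamma\subseteq H_0$. By induction on the number of vertices, we construct $\chi$ for every such $\Gamma$, with $L_\Gamma(\chi)\le3\ex(\Gamma)/g$.

If $\ex(\Gamma)=0$, then $\Gamma$ is a pseudoforest and we take $\chi=0$. If some vertex has degree at most one, we delete it, apply induction, and give it the value of its neighbor (or $0$ if it has none).

Otherwise, take a component of excess $\xi\ge1$, say with $s$ vertices. Suppressing its vertices of degree two leaves a multigraph of minimum degree at least three and excess $\xi$. This multigraph has at most $3\xi$ edges, and each of them stands for a path of $\Gamma$ whose ends may coincide. Suppose all these paths had fewer than $3g$ edges. Then $s\le9g\xi\le9gh$, so $n/s\ge k/(9g)\ge e^{90g}$. This gives $\xi\ge s/(9g)\ge10s/\ln(n/s)$, contradicting (b).

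So one of the paths has at least $3g$ edges. Delete its inner vertices. If its ends coincide, the component stays connected. If they do not, the minimum degree stays at least two, so every resulting component has nonnegative excess. In both cases $\ex$ drops by exactly one.

Apply induction, and extend $\chi$ along the path as follows. Give it the value $0$ after $g$ edges and the value $1$ after $2g$ edges, and interpolate linearly on the three segments. This adds at most $3/g$ to $L_\Gamma(\chi)$. Each of the two sets omits an inner vertex of the path, so the graph it induces gains only pendant or isolated paths.
\end{proof}

\subsection{Proof of the Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $(80q)^{1/q}\le2$ and $\tau\le n$, the number of batches is at most $20/\eta+1\le1600\,n^{2/q}+1$.

Let $n_0$ be the dimension. From $X+Y=2I+0.2\,tM$ and \eqref{eq:pot} we get
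\[
\Psi\triangleq\tr X^{-q}+\tr Y^{-q}-2n_0+2q\tr M=\Phi+0.2\,q\,(10-t)\tr M\ge\Phi\ge0 .
\]
Stop the process just before its first unsafe step. By Lemma~\ref{lem:step}, $\Psi$ is then a nonnegative supermartingale, and its initial value is at most $2q\tau$. By the maximal inequality, it ever exceeds $40q\tau$ with probability at most $1/20$.

Next, condition on the start of a batch whose first step is safe. If $N=1$, then $W=0$. If $N>1$, the matrices $(X^\circ)^{-1/2}ww^{\rot}(X^\circ)^{-1/2}$ of the batch are independent and have norm at most $\theta$. Their expectations add up to at most $(\eta/\mu)I$. By Lemma~\ref{lem:chernoff}, the condition $W\preceq X^\circ/2$ fails during the batch with probability at most
\[
n\,(2e\eta/\mu)^{10q}\le n^{-9}\,3^{-10q}.
\]
Summed over the batches, this is less than $1/100$. Adding the probability of a wrong estimate, we find that all steps are safe with probability at least $9/10$.

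In that case $X,Y\succ0$ at time $t=10$, which means
\[
-\tfrac1{10}(I+M)\prec\tfrac1{10}A-M\prec\tfrac1{10}(I+M).
\]
The error bound follows from $M\preceq I$. Each step adds at most one vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Theorem~\ref{thm:general} to the vectors $\sqrt{w_e}\,L_G^{+/2}b_e$ with $\tau=n$. This gives a reweighted subgraph $G'$ with $m'\le4800qn$ edges and $\kappa(G,G')\le3/2$.

Let $c_2=9600c_1$. If $h<c_2q$, return $\textsc{Tree}(G',r)$ for any vertex $r$. By Lemma~\ref{lem:tree}, its relative condition number is $O(qn\log(qn))$. This is $O(q^2k\log(qk))$, because $n\le c_2qk$.

Otherwise let $z=\lceil c_2qm'/h\rceil$. Then $z\le m'$ and $z=O(q^2k)$. Run $\textsc{Forest}(G',z)$, and let $K$, $B$ and $L_2$ be as in Lemma~\ref{lem:forest}. The vectors $v_e=\sqrt{w_e}\,B^{+/2}b_e$ for $e\in E_2$ satisfy the assumptions of Theorem~\ref{thm:general} with $\tau=\min\{n,\lceil c_1m'/z\rceil\}$. The theorem selects at most $4800q\tau\le c_2qm'/z\le h$ edges. Define $H$ by
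\[
L_H=KL_F+\sum_{e\in E_2}c_ew_eb_eb_e^{\rot}.
\]
Then $H$ is a reweighted subgraph of $G$ with at most $n-1+h$ edges, and $\frac45B\preceq L_H\preceq\frac65B$. By Lemma~\ref{lem:forest},
\[
\kappa(G,H)\le\tfrac94(K+1)=O\bigl(q^2k\log(qk)\bigr).
\]
All random choices succeed with probability at least $4/5-n^{-8}>3/4$. With exact resistances, this proves existence for arbitrary weights.

For the running time, note that $\widetilde R_i\le8/\mu$ in a safe step, so every nonzero coefficient is at least $\theta\mu/80$. The weights of $G'$ are also at most $6/5$ times the largest weighted degree of $G$. Thus $G'$ again has polynomially bounded weight ratios. By Lemmas~\ref{lem:fastR} and~\ref{lem:fastF}, the forest costs $\widetilde O(m)$ time and each of the $O(n^{2/q})$ batches costs $\widetilde O(mn^{1/q})$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G$ satisfy Lemma~\ref{lem:random}, and suppose $L_H\preceq L_G\preceq\kappa L_H$. Then $H$ is connected and spanning. Its weights are at most $4$, as we see by testing on indicator vectors of vertices. Let $H_0$ be $H$ with unit weights, and let $\lambda$ be the second smallest eigenvalue of $L_{H_0}$. Then $L_{H_0}\succeq L_G/(4\kappa)$, so $\lambda\ge1/(8\kappa)$.

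If $k<e^{120}$, the claim follows from $\kappa\ge1$ once $c$ is small enough. Otherwise take $g$ and $\chi$ from Lemma~\ref{lem:chi}. One of the functions $\chi$ and $1-\chi$, call it $f$, has $\|f\|^2\ge n/4$. Its support induces a pseudoforest, in which at most one component has more than $n/2$ vertices. Remove one vertex from the cycle of that component, if it has one. Then remove a centroid from the remaining tree with more than $n/2$ vertices, if there is one. Set $f=0$ at these at most two vertices. Now
\[
L_{H_0}(f)\le 3h/g+8,\qquad\|f\|^2\ge n/4-2,
\]
and every component of the support has at most $n/2$ vertices.

The restriction $f_i$ of $f$ to such a component satisfies
\[
L_{H_0}(f_i)\ge\lambda\bigl(\|f_i\|^2-(\mathbf 1^{\rot}f_i)^2/n\bigr)\ge\lambda\|f_i\|^2/2 .
\]
No edge of $H_0$ joins two of these components, so the left-hand sides add up to $L_{H_0}(f)$. We conclude that
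\[
\kappa\ge\frac1{8\lambda}\ge\frac{n/4-2}{16\,(3h/g+8)}=\Omega\bigl(\min\{n,\,k\log k\}\bigr).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AN} I. Abraham and O. Neiman. Using petal-decompositions to build a low stretch spanning tree. STOC 2012.
\bibitem{AZLO} Z. Allen-Zhu, Z. Liao and L. Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. STOC 2015.
\bibitem{ABLT} S. Arora, B. Bollob\'as, L. Lov\'asz and I. Tourlakis. Proving integrality gaps without knowing the linear program. \emph{Theory of Computing} 2, 2006.
\bibitem{Awe} B. Awerbuch. Complexity of network synchronization. \emph{J. ACM} 32, 1985.
\bibitem{BKMT} A. Basu, P. K. Kothari, R. Meka and S. Tudose. Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.
\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.
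\bibitem{Bol} B. Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1, 1980.
\bibitem{CDG} T.-H. H. Chan, M. Dinitz and A. Gupta. Spanners with slack. ESA 2006.
\bibitem{CMM} M. Charikar, K. Makarychev and Y. Makarychev. Local global tradeoffs in metric embeddings. \emph{SIAM J. Comput.} 39, 2010.
\bibitem{Coh} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.} 55, 1997.
\bibitem{CNW} M. B. Cohen, J. Nelson and D. P. Woodruff. Optimal approximate matrix product in terms of stable rank. ICALP 2016.
\bibitem{EEST} M. Elkin, Y. Emek, D. A. Spielman and S.-H. Teng. Lower-stretch spanning trees. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.
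\bibitem{JS} A. Jambulapati and A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. SODA 2021.
\bibitem{KMST} A. Kolla, Y. Makarychev, A. Saberi and S.-H. Teng. Subgraph sparsification and nearly optimal ultrasparsifiers. STOC 2010.
\bibitem{KMP} I. Koutis, G. L. Miller and R. Peng. Approaching optimality for solving SDD linear systems. FOCS 2010.
\bibitem{LS} Y. T. Lee and H. Sun. Constructing linear-sized spectral sparsification in almost-linear time. FOCS 2015. Numbering follows the arXiv version.
\bibitem{PSZZ} R. Peng, S. Sachdeva, P. Zhang and Y. Zhao. Nested effective resistance partitions and Eulerian sparsification. arXiv:2612.03239, 2026.
\bibitem{RR} V. Reis and T. Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.
\bibitem{SS} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40, 2011.
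\bibitem{ST} D. A. Spielman and S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
\bibitem{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\end{thebibliography}

\section{Omitted Proofs}

\subsection{Estimates for Random Regular Graphs}\label{sec:random}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
By Friedman's theorem~\cite{Fri}, with probability $1-o(1)$ the second largest adjacency eigenvalue is at most $2\sqrt3+0.01<3.5$. This gives (a).

For (b), pair up $4n$ half-edges uniformly at random. The resulting multigraph is simple with probability bounded away from zero, and conditioned on this it is uniform~\cite{Bol}. So it suffices to work in this model. Any $j\le n$ prescribed pairs all occur with probability at most $(2n)^{-j}$.

Let $s\le e^{-10}n$ and $\xi=\lceil10s/\ln(n/s)\rceil$, so that $1\le\xi\le s$. The probability that some $s$ vertices span at least $s+\xi$ edges is at most
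\[
\binom ns\binom{8s^2}{s+\xi}(2n)^{-s-\xi}\le(4e^2)^s\Bigl(\frac{4es}{n}\Bigr)^{\xi}\le30^s\Bigl(\frac sn\Bigr)^{\xi/2}\le30^s\min\bigl\{e^{-5s},\sqrt{s/n}\bigr\}.
\]
Since $30<e^5$, the sum over $s$ tends to zero by dominated convergence.
\end{proof}

\subsection{Implementation of the Algorithm}

Here all weight ratios are $n^{O(1)}$, and we count arithmetic operations. We use the solver of~\cite{ST}. Given a Laplacian $B$ with $m$ edges and a vector $b\perp\mathbf 1$, it computes $B^+b$ to relative error $n^{-C}$ in the $B$-norm, in $\widetilde O(m)$ time and with probability $1-n^{-C}$, for any constant $C$. The first lemma follows the implementations in~\cite{SS,LS}.

\begin{lem}\label{lem:fastR}
Let $B$ be the Laplacian of a connected graph with $O(m)$ edges, and let $v_e=\sqrt{w_e}\,B^{+/2}b_e$ for a subset of those edges. If $X,Y\succeq\mu I$, then estimates with $R_e\le\widetilde R_e\le4R_e$ can be computed with high probability in $\widetilde O(m/\mu)=\widetilde O(mn^{1/q})$ time.
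\end{lem}

\begin{proof}
Let $Z\in\{X,Y\}$. As $X+Y\preceq4I$, we have $\mu I\preceq Z\preceq4I$. Also $Z=B^{+/2}\widehat ZB^{+/2}$ for an explicit matrix $\widehat Z$ with $O(m)$ nonzero entries. Expand
\[
Z^{-1/2}=\tfrac12\bigl(I-(I-Z/4)\bigr)^{-1/2}
\]
as a binomial series in $I-Z/4$. Its coefficients lie in $[0,1]$, and $0\preceq I-Z/4\preceq(1-\mu/4)I$. Truncating at degree $O(\mu^{-1}\log(2/\mu))$ therefore gives a polynomial $p$ with $0.99\,Z^{-1/2}\preceq p(Z)\preceq Z^{-1/2}$.

Write $B=D^{\rot}D$, where $D$ is the weighted incidence matrix. Then
\[
\|p(Z)v_e\|^2=w_e\,\bigl\|D\,p(B^+\widehat Z)B^+b_e\bigr\|^2 .
\]
By the Johnson--Lindenstrauss lemma, a random matrix $\Pi$ with $O(\log n)$ rows preserves all these norms within a factor $1\pm0.01$ with high probability. Each row of $\Pi D\,p(B^+\widehat Z)B^+$ takes $\deg p+1$ solves by Horner's rule. After that, each estimate takes $O(\log n)$ time.

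Horner's rule multiplies only by a contraction in the $B$-norm, so the errors of the solver accumulate at most polynomially. For large $C$ they are negligible against $\|v_e\|^2\ge n^{-O(1)}$. Adding the estimates for $X$ and $Y$ and doubling the sum gives $\widetilde R_e$.
\end{proof}

\begin{lem}\label{lem:fastF}
The procedures $\textsc{Tree}$ and $\textsc{Forest}$ run in $\widetilde O(m)$ time.
\end{lem}

\begin{proof}
For each subproblem we store $d$, a shortest-path tree, and a heap of the vertices ordered by $d$. We first show that a split producing the cone $C$ costs $\widetilde O(\vol_\Gamma(C))$. By definition,
\[
\eps\Delta-s(v)=\min_{p\in P}\bigl\{\eps(\Delta-d(p))+\dist(p,v)+d(p)-d(v)\bigr\}.
\]
This is a multi-source distance under the nonnegative arc lengths $\ell_{uv}+d(u)-d(v)$, in which the source $p$ has offset $\eps(\Delta-d(p))$. Run Dijkstra's algorithm, inserting the sources one at a time as we walk back from the far end of $P$. It lists the vertices by decreasing $s$, and it lists $C_a$ in $\widetilde O(\vol_\Gamma(C_a))$ time.

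Scan the intervals from the proof of Lemma~\ref{lem:grow} downward from the top of $\mathcal I$. Stop at the first one on which the volume at most doubles, and find the best threshold in it by a sweep. The explored volume is then at most twice that of the chosen cone. In $\textsc{Forest}$ this always succeeds within the upper half of $\mathcal I$. In $\textsc{Tree}$ the explored volume may first exceed $m_\Gamma$. In that case we process all of $\Gamma$ and use the lower half of $\mathcal I$. The chosen cone then has volume above $m_\Gamma$, so the cost is again $\widetilde O(\vol_\Gamma(C))$.

By Lemma~\ref{lem:cone}, the data stored for $\Gamma$ remain valid for $\Gamma[\bar C]$ once $C$ is deleted. The data for $\Gamma[C]$ are computed afresh within the same time bound.

The radius of the subproblem containing a given vertex never increases. By \eqref{eq:c3}, it drops by a factor of more than $5$ whenever the vertex is placed in a cone. All radii of subproblems with at least two vertices lie within a factor $n^{O(1)}$ of each other. Hence each vertex is placed in $O(\log n)$ cones, and the total time is $\widetilde O(m)$.
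\end{proof}

\end{document}
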